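\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\sig}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}
\title[Exact Berry-Esseen rates under strong mixing]{Exact Berry-Esseen rates for non-stationary strongly mixing sequences and Markov chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

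\begin{abstract}
We determine the worst possible rate in the central limit theorem, in the uniform metric, for sums of $N$ uniformly bounded strongly mixing random variables with variance of order $N$. No stationarity is assumed. For exponential mixing the rate is $(\ln N)^{1/4}N^{-1/2}$. When the mixing coefficients are $O(k^{-a})$, $a>2$, the rate is $N^{-a/(2a+1)}$. Both rates are attained by pairwise independent signs. In particular, the Berry-Esseen theorem is false for non-stationary strongly mixing sequences, and we show that no mixing rate short of $m$-dependence restores it. In contrast, for additive functionals of inhomogeneous Markov chains we obtain the classical rate $N^{-1/2}$ whenever $a>2$, without any ellipticity, contraction or recurrence assumption. Our upper bounds also cover unbounded summands and variances of sublinear growth.
\end{abstract}
\maketitle

\section{Introduction}
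Let $Y_1,Y_2,\dots$ be centered and uniformly bounded random variables. Write $S_N=Y_1+\dots+Y_N$, $\sig_N^2=\Var(S_N)$ and
\begin{equation}\label{Delta}
\Delta_N=\sup_{t\in\bbR}\left|\bbP(S_N\leq t\sig_N)-\Phi(t)\right|,
\end{equation}
where $\Phi$ denotes the standard normal distribution function. For independent summands the Berry-Esseen theorem gives $\Delta_N=O(\sig_N^{-1})$, and the simple random walk shows that nothing better is possible. For the rest of the introduction we suppose that $\sig_N^2$ is of order $N$, so that the classical rate is $N^{-1/2}$.

This rate is known for several kinds of dependent sequences. They include $m$-dependent variables \cite{Stein,CS}, functionals of recurrent homogeneous Markov chains \cite{Bo1,Bo2}, stationary sequences with $\sum k\phi(k)<\infty$, where $\phi$ is the uniform mixing coefficient \cite{Rio96}, and stationary functions of iid sequences \cite{Jir,Jir26}. In the non-stationary setting, Dolgopyat and Hafouta \cite{DH} proved the Berry-Esseen theorem for uniformly elliptic inhomogeneous Markov chains, using the structure theory of \cite{DS}. Ellipticity was later replaced by $\phi$-mixing of the chain \cite{HW}, see also \cite{Ha25}. These non-stationary results rely on the contraction of transition operators.

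It is natural to ask what mixing gives by itself. The standard assumption in the central limit theorem (CLT) is Rosenblatt's strong mixing condition. Developing the method of Stein \cite{Stein}, Tikhomirov \cite{Tik} proved that $\Delta_N=O(N^{-1/2}\ln^2N)$ for stationary sequences with three moments and exponentially decaying strong mixing coefficients. He also obtained weaker bounds for polynomial mixing. The method was extended to non-stationary sequences by Sunklodas \cite{Sun}. We refer to \cite{Rio95,Ha21,WH} for further bounds, all of which lose at least a logarithmic factor. The rate $N^{-1/2}$ was reached, for stationary strongly mixing sequences, in the Wasserstein metric \cite{DR} and for sample quantiles \cite{LS}. The latter paper points out that for sums the rate $N^{-1/2}$ was not known even under exponential mixing. One could therefore suspect that the loss comes only from the proofs.

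In the present paper we show that without stationarity a loss is unavoidable, and we find its exact size. Our results are as follows.
\begin{itemize}
\item For exponential mixing, $\Delta_N=O((\ln N)^{1/4}N^{-1/2})$, and this is optimal.
\item For mixing coefficients $O(k^{-a})$ with $a>2$, $\Delta_N=O(N^{-a/(2a+1)})$, and this is optimal.
\item The bound $\Delta_N=O(N^{-1/2})$ can fail however fast the coefficients decay.
\item For inhomogeneous Markov chains with mixing coefficients $O(k^{-a})$, $a>2$, there is no loss: $\Delta_N=O(N^{-1/2})$.
\end{itemize}
Thus, when the variance grows linearly, the ellipticity in \cite{DH} can be weakened to polynomial strong mixing, while the Markov property cannot be traded for any positive strong mixing rate. Our upper bounds apply to stationary sequences in particular. The examples are not stationary, and we make no claim of optimality within the stationary class.

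Let us explain the exponent $1/4$. An oscillation of the law of $S_N$ with wavelength $h$ can contribute $h/\sqrt N$ to $\Delta_N$. To exclude it we have to bound the characteristic function at the frequency $\xi=1/h$. Our main tool is an inequality which allows us to delete a block of $k$ consecutive summands from $e^{i\xi S_N}$, and then to factor the expectation with an error given by the mixing coefficient $\al(k)$. The deleted block is not required to be negligible. It is only required that its characteristic function is not too close to $0$. This is clear when $k\ll h^2$. Under exponential mixing we show that it remains true for $k\ll h^4$, and that it can fail at a length of order $h^4$. The error is therefore about $e^{-ch^4}$, which becomes a power of $N$ when $h$ is of order $(\ln N)^{1/4}$.

The paper is organized as follows. The results are stated in Section \ref{Main}, and Section \ref{Back} collects standard estimates. In Section \ref{Char} we prove the inequality described above and reduce the upper bounds to the decay of the characteristic function away from the origin. Markov chains are treated in Section \ref{Markov}. Sections \ref{Poly} and \ref{Expo} deal with polynomial and exponential mixing, respectively. Each of them contains an upper bound followed by the matching examples.

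\section{Main results}\label{Main}
Let $X_1,\dots,X_N$ be random variables with values in arbitrary measurable spaces, and let $Y_n=f_n(X_n)$ be real valued. One can always take $X_n=Y_n$. We assume that for some $p\in(3,\infty]$,
\begin{equation}\label{Mom}
\bbE Y_n=0\quad\text{and}\quad\|Y_n\|_p\leq1\quad\text{for all }n.
\end{equation}
Let $\cF_{\leq j}$ and $\cF_{\geq j}$ be the $\sig$-algebras generated by $\{X_n:n\leq j\}$ and $\{X_n:n\geq j\}$. The strong mixing coefficients are
$$
\al(k)=\sup_j\sup\left\{|\bbP(E\cap F)-\bbP(E)\bbP(F)|:E\in\cF_{\leq j},\ F\in\cF_{\geq j+k}\right\},\quad k\geq1.
$$
Our examples satisfy stronger mixing conditions. Let $\beta(k)$ be the supremum over $j$ of the total variation distance between the joint law of $(X_n)_{n\leq j}$ and $(X_n)_{n\geq j+k}$ and the product of their laws. Let $\rho(k)$ be the supremum over $j$ of the maximal correlation between $L^2(\cF_{\leq j})$ and $L^2(\cF_{\geq j+k})$. Then $\al(k)\leq\min(\beta(k),\rho(k))$, see \cite{Brad}.

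By a \emph{sign sequence} we mean a finite or infinite sequence of pairwise independent variables $X_n=Y_n$ with $\bbP(Y_n=\pm1)=\frac12$. For such a sequence $\sig_N^2=N$.

\subsection{Exponential mixing}
We first assume that for some $A,b,\gamma>0$,
\begin{equation}\label{ExpMix}
\al(k)\leq Ae^{-bk^\gamma}\quad\text{for all }k\geq1.
\end{equation}

\begin{theorem}\label{ThExp}
Under \eqref{Mom} and \eqref{ExpMix} there is $C=C(A,b,\gamma,p)$ such that if $\sig_N\geq2$ then
$$
\Delta_N\leq C\left(\frac N{\sig_N^3}+\frac{(\ln\sig_N)^{\frac1{2\gamma(1+\gamma)}}}{\sig_N}\right).
$$
In particular, if $\gamma=1$ and $\sig_N^2\geq cN$ for some $c>0$, then $\Delta_N=O\left((\ln N)^{1/4}N^{-1/2}\right)$.
\end{theorem}

The logarithmic factor cannot be improved.

\begin{theorem}\label{ThExpOpt}
For all $A,b,\gamma>0$ there is $c>0$ such that for every large $N$ there exists a sign sequence of length $N$ with $\max(\beta(k),\rho(k))\leq Ae^{-bk^\gamma}$ for all $k$ and
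$$
\Delta_N\geq c\,(\ln N)^{\frac1{2\gamma(1+\gamma)}}N^{-1/2}.
$$
There is also an infinite sign sequence with the same mixing bound for which this inequality holds for infinitely many $N$.
\end{theorem}

\begin{theorem}\label{ThAny}
For every sequence of positive numbers $b_k$ there exists an infinite sign sequence with $\max(\beta(k),\rho(k))\leq b_k$ for all $k$ and $\limsup_{N\to\infty}\sqrt N\Delta_N=\infty$.
\end{theorem}

If $\al(k)=0$ for some $k$, then the sequence is $m$-dependent and $\Delta_N=O(N/\sig_N^3)$, see \cite{CS}. So $m$-dependence is the only bound on $\al$, $\beta$ or $\rho$ which implies the Berry-Esseen theorem.

\subsection{Polynomial mixing}
Next we assume that
\begin{equation}\label{PolMix}
\al(k)\leq Ak^{-a}\quad\text{for all }k\geq1,\quad\text{where }a>\frac{2p}{p-3}.
\end{equation}
For bounded summands ($p=\infty$) the restriction on the exponent is $a>2$.

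\begin{theorem}\label{ThPol}
Under \eqref{Mom} and \eqref{PolMix} there is $C=C(A,a,p)$ such that if $\sig_N>0$ then
$$
\Delta_N\leq C\left(\frac N{\sig_N^3}+\sig_N^{-\frac{2a}{2a+1}}\right).
$$
\end{theorem}

\begin{theorem}\label{ThPolOpt}
For all $A,a>0$ there is $c>0$ such that for every large $N$ there exists a sign sequence of length $N$ with $\beta(k)\leq Ak^{-a}$ for all $k$ and
$$
\Delta_N\geq cN^{-\frac a{2a+1}}.
$$
There is also an infinite sign sequence with the same mixing bound for which this inequality holds for infinitely many $N$.
\end{theorem}

\subsection{Inhomogeneous Markov chains}
For Markov chains the second term in Theorem \ref{ThPol} disappears.

\begin{theorem}\label{ThMarkov}
Let $\{X_n\}$ be a Markov chain satisfying \eqref{PolMix}, and let $Y_n=f_n(X_n)$ satisfy \eqref{Mom}. Then there is $C=C(A,a,p)$ such that if $\sig_N>0$ then
$$
\Delta_N\leq CN\sig_N^{-3}.
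$$
\end{theorem}

Functionals $f_n(X_n,X_{n+1})$ are covered by passing to the chain $(X_n,X_{n+1})$. The threshold $2p/(p-3)$ is the one in Bolthausen's theorem for recurrent homogeneous chains \cite{Bo1,Bo2}. His proof uses regeneration, which is not available here. Theorem \ref{ThMarkov} also yields the bound $O(\sig_N^{-1})$ of \cite{DH}, with no assumption on the growth of the variance, see Remark \ref{RemDH}.

\section{Background}\label{Back}
In the proofs of the upper bounds we always assume \eqref{Mom} and \eqref{PolMix}. Note that \eqref{ExpMix} implies \eqref{PolMix} for any fixed $a$, with a different $A$. The letters $C,c$ denote positive constants depending only on the parameters in these assumptions, unless another dependence is indicated. We write $\sig=\sig_N$ and $s=1-3/p$, so that $as>2$.

An \emph{interval} is a set of consecutive integers in $[1,N]$. Two disjoint intervals are \emph{$L$-separated} if at least $L$ integers lie between them. For an interval $I$ put
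$$
S_I=\sum_{n\in I}Y_n,\qquad V(I)=\Var(S_I),\qquad R(I)=|I|/V(I).
$$

\subsection{Mixing and variance estimates}
For complex variables we write $\Cov(U,W)=\bbE[UW]-\bbE U\,\bbE W$. If $U$ is $\cF_{\leq j}$-measurable, $W$ is $\cF_{\geq j+k}$-measurable and $1/q+1/r<1$, then Davydov's inequality \cite{Dav} states that, with an absolute constant,
\begin{equation}\label{Davydov}
|\Cov(U,W)|\leq C\al(k)^{1-1/q-1/r}\|U\|_q\|W\|_r.
\end{equation}
In particular $|\bbE[Y_jY_k]|\leq C|k-j|^{-as}$ for $j\neq k$. As $as>2$, there is $K\geq1$ such that $V(I)\leq K|I|$, and $|\Cov(S_I,S_J)|\leq K$ for disjoint intervals $I,J$. Hence, if $I$ is split into intervals $I_1,\dots,I_m$, then
\begin{equation}\label{Add}
\Big|V(I)-\sum_{j=1}^mV(I_j)\Big|\leq2K(m-1).
\end{equation}
Adding one point to an interval thus changes $V$ by at most $3K$. Also $R(I)\geq1/K$ and $N/\sig^3\geq1/(K\sig)$. So the upper bounds are trivial for bounded $\sig$, and we assume from now on that $\sig$ is large.

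\begin{lemma}\label{Select}
Let $u\geq5K$, $L\geq1$ and $V(I)\geq4u$. Then $I$ contains at least $V(I)/(16u+8KL)$ pairwise $L$-separated intervals $J$ with $V(J)\geq u$ and $|J|\leq8uR(I)$.
\end{lemma}
\begin{proof}
Go through $I$ from left to right, closing a block as soon as its variance reaches $u$. We get $n$ blocks with variances in $[u,u+3K]$, and possibly a remainder with variance less than $u$. By \eqref{Add}, $V(I)\leq2u(n+1)$, and so $n\geq V(I)/(4u)$. At least $n/2$ blocks have length at most $2|I|/n\leq8uR(I)$. Among them keep every $(q+1)$-th, starting with the first, where $q=\lceil KL/u\rceil$. Each block has length at least $u/K$, so the blocks we keep are $L$-separated. Their number is at least $n/(2q+2)\geq V(I)/(16u+8KL)$.
\end{proof}

\subsection{The smoothing inequality}
Let $\Phi_N(\xi)=\bbE e^{i\xi S_N}$. By Esseen's inequality \cite[\S XVI.3]{Feller}, for every $h>0$,
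\begin{equation}\label{Esseen}
\Delta_N\leq C\int_0^{1/h}\left|\Phi_N(\xi)-e^{-\sig^2\xi^2/2}\right|\frac{d\xi}\xi+\frac{Ch}\sig.
\end{equation}

\section{Characteristic functions under strong mixing}\label{Char}
Let $0<\xi\leq1$. Our substitute for the norm of a product of perturbed transition operators is
\begin{equation}\label{kappa}
\ka(I)=\ka_\xi(I)=\sup_{U,W}\left|\bbE\left[Ue^{i\xi S_I}W\right]\right|.
\end{equation}
Here $|U|,|W|\leq1$, the variable $U$ is a function of the $X_n$ to the left of $I$, and $W$ is a function of the $X_n$ to the right of $I$. We set $\ka(\emptyset)=1$. Clearly $|\bbE e^{i\xi S_I}|\leq\ka(I)\leq1$, and $\ka(I)\leq\ka(J)$ when $J\subset I$.

\subsection{Estimates around the origin}
Fix $\delta\in(0,s)$ with $a(s-\delta)>2$, and let
$$
\ka^*(\xi)=\max\{\ka_\xi(I):V(I)\geq\sig^2/4\}.
$$
The next lemma is proved by the Lindeberg method, which was adapted to strongly mixing sequences by Rio \cite{Rio95}. We keep track of $\ka$ in the error terms.

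\begin{lemma}\label{Lind}
For every interval $I$,
\begin{equation}\label{Lind1}
\left|\bbE e^{i\xi S_I}-e^{-V(I)\xi^2/2}\right|\leq C|I|\xi^3.
\end{equation}
Moreover,
\begin{equation}\label{Lind2}
\left|\Phi_N(\xi)-e^{-\sig^2\xi^2/2}\right|\leq CN\xi^3\left(e^{-\sig^2\xi^2/4}+\ka^*(\xi)^\delta+\sig^{-\delta}\right).
\end{equation}
\end{lemma}
\begin{proof}
Put $Z_j=e^{i\xi S_{[j,N]}}$, $g_j=\bbE Z_j$, $V_j=V([j,N])$ and $\ka_j=\ka([j,N])$, where the interval is empty for $j>N$. The sequence $\ka_j$ is non-decreasing. Since $\bbE(Z_{m+1}|\cF_{\leq m})$ is bounded by $1$ and has $L^1$ norm at most $\ka_{m+1}$, H\"older's inequality gives
\begin{equation}\label{Holder}
|\bbE[UZ_{m+1}]|\leq\|U\|_{p/3}\,\ka_{m+1}^s\quad\text{for }\cF_{\leq m}\text{-measurable }U.
\end{equation}
Let $D_j=e^{i\xi Y_j}-1$ and $D_j^\circ=D_j-\bbE D_j$. Both have $L^p$ norm at most $2\xi$. Using the identity $Z_{j+1}=1+\sum_{k>j}D_kZ_{k+1}$ twice, we get
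\begin{equation}\label{Expand}
g_j-g_{j+1}=\bbE[D_j]g_{j+1}+\sum_{k>j}\bbE[D_j^\circ D_k]g_{k+1}+\sum_{m>k>j}\Cov(D_j^\circ D_k,D_mZ_{m+1}).
\end{equation}
Denote $e_{j,r}=\min(r^{-a},\ka_{j+r+1})^s$.

Consider a term of the last sum with $m-j=r$. By \eqref{Holder} it is $O(\xi^3\ka_{m+1}^s)$. It is also $O(\xi^3r^{-as})$. Indeed, if $m-k\geq r/2$ we apply \eqref{Davydov} directly. If $k-j\geq r/2$ we apply it to both $\bbE[D_j^\circ\cdot D_kD_mZ_{m+1}]$ and $\bbE[D_j^\circ D_k]$. So the last sum is $O(\xi^3\sum_rre_{j,r})$.

Now let $k-j=r$. Since $\|D_j-i\xi Y_j\|_{p/2}\leq\xi^2$, \eqref{Davydov} gives
$$
\bbE[D_j^\circ D_k]=-\xi^2\bbE[Y_jY_k]+O(\xi^3r^{-as}).
$$
We have $|g_{k+1}|\leq\ka_{k+1}$, and $|g_{k+1}-g_{j+1}|\leq r\xi\ka_{k+1}^s$ by \eqref{Holder}. Therefore
$$
\bbE[D_j^\circ D_k]g_{k+1}=-\xi^2\bbE[Y_jY_k]g_{j+1}+O(\xi^3re_{j,r}).
$$
Finally, $\bbE D_j=-\xi^2\bbE Y_j^2/2+O(\xi^3)$ and $|g_{j+1}|\leq e_{j,1}$. The number $V_j-V_{j+1}=\bbE Y_j^2+2\sum_{k>j}\bbE[Y_jY_k]$ is bounded, so \eqref{Expand} becomes
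$$
g_j=e^{-(V_j-V_{j+1})\xi^2/2}g_{j+1}+O\Big(\xi^3\sum_{r\geq1}re_{j,r}\Big).
$$
Multiplying by $e^{-(\sig^2-V_j)\xi^2/2}$ and summing over $j$, we obtain
\begin{equation}\label{Tele}
\left|\Phi_N(\xi)-e^{-\sig^2\xi^2/2}\right|\leq C\xi^3\sum_{j=1}^Ne^{-(\sig^2-V_j)\xi^2/2}\sum_{r\geq1}re_{j,r}.
\end{equation}
By \eqref{Add}, $\sig^2-V_j\geq-2K$, and the inner sum is bounded since $as>2$. No lower bound on $\sig$ has been used so far. Applying this to the sequence $(Y_n)_{n\in I}$ gives \eqref{Lind1}.

To get \eqref{Lind2}, note that if $V_j\leq\sig^2/2$ then the exponential in \eqref{Tele} is at most $e^{-\sig^2\xi^2/4}$. If $V_j>\sig^2/2$, then $V_{j+r+1}\geq\sig^2/4$ whenever $r+1\leq\sig^2/(12K)$. For these $r$ we have $e_{j,r}\leq r^{-a(s-\delta)}\ka^*(\xi)^\delta$. The remaining $r$ contribute $O(\sig^{-2(as-2)})=O(\sig^{-\delta})$ to the inner sum.
\end{proof}

\begin{lemma}\label{Seeds}
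For every $\theta\in(0,1)$ and $d\geq1$ there are $c,t_0>0$ with the following property. If $\xi R(I)\leq c$ and $t:=\xi\sqrt{V(I)}\geq t_0$, then $I$ contains at least $ct$ pairwise $(dt/\xi^2)$-separated intervals $J$ with $\ka(J)\leq\theta$.
\end{lemma}
\begin{proof}
Let $J$ be any interval and remove $r=\lceil\xi^{-1/2}\rceil$ points from each of its ends. This changes $e^{i\xi S_J}$ by at most $2r\xi$ in $L^1$. After the removal the three factors in \eqref{kappa} decouple with an error $C\al(r)$. Thus $\ka(J)\leq|\bbE e^{i\xi S_J}|+C\xi^{1/2}$, and by \eqref{Lind1},
$$
\ka(J)\leq e^{-V(J)\xi^2/2}+C|J|\xi^3+C\xi^{1/2}.
$$
Take $B\geq5K$ with $e^{-B/2}\leq\theta/2$, and let $t_0=2\sqrt B$. Lemma \ref{Select}, with $u=B/\xi^2$ and $L=dt/\xi^2$, gives at least $t^2/(16B+8Kdt)$ intervals. Since $\xi\leq Kc$, each of them satisfies $\ka(J)\leq\theta/2+8CBc+C\sqrt{Kc}$. It remains to take $c$ small.
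\end{proof}

\subsection{Deleting a block}
The following inequality is the main step in the upper bounds. The idea is to insert into \eqref{kappa} an average of factors, each of which cancels one block of the sum. By the law of large numbers this average is close to $1$. A variance bound for an average of local factors is also used in \cite{Tik}, where it serves to derive a differential equation for $\Phi_N$.

\begin{lemma}\label{Cut}
Let $k,M,d$ be positive integers and let $0<\mu\leq1$. Suppose that $|\bbE e^{i\xi S_J}|\geq\mu$ for every interval $J$ of length $k$. If $I$ contains two $4dMk$-separated intervals $I_1$ and $I_2$, then
$$
\ka(I)\leq C_d\mu^{-2d}\left(\ka(I_1)\ka(I_2)+\al(k)+M^{-d}\right).
$$
\end{lemma}
\begin{proof}
Let $I_1$ be to the left of $I_2$. Between them choose $2dM$ pairwise $k$-separated intervals of length $k$. Divide these into $2d$ consecutive groups $\mathcal G_1,\dots,\mathcal G_{2d}$ of $M$ intervals each, and set
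$$
G_l=\frac1M\sum_{J\in\mathcal G_l}\frac{e^{-i\xi S_J}}{\bbE e^{-i\xi S_J}},\qquad Q=\prod_{l=1}^{2d}(1-G_l).
$$
The summands of $G_l$ have mean $1$ and modulus at most $1/\mu$. By \eqref{Davydov} and the summability of $\al$, we have $\bbE|1-G_l|^2\leq C\mu^{-2}/M$. The groups are $k$-separated and $|1-G_l|\leq2/\mu$, so repeated use of \eqref{Davydov} gives
\begin{equation}\label{Qsmall}
\bbE|Q|\leq\prod_l\bbE|1-G_l|+C_d\mu^{-2d}\al(k)\leq C_d\mu^{-2d}\left(M^{-d}+\al(k)\right).
\end{equation}

Let $Z=Ue^{i\xi S_I}W$ be as in \eqref{kappa}, and write $\bbE Z=\bbE[ZQ]+\bbE[Z(1-Q)]$. The first term is bounded by \eqref{Qsmall}. The variable $1-Q$ is a linear combination of products $\prod_{J\in\mathcal A}e^{-i\xi S_J}$, where $\mathcal A$ is a nonempty family containing at most one interval from each group. The moduli of the coefficients sum to at most $(2/\mu)^{2d}$.

Fix $\mathcal A$ and some $J_0\in\mathcal A$. In $Z\prod_{J\in\mathcal A}e^{-i\xi S_J}$ the summands from $J_0$ cancel. Hence this variable equals $Z_-Z_+$, where $|Z_\pm|\leq1$, $Z_-$ depends only on the $X_n$ to the left of $J_0$, and $Z_+$ only on those to the right. The variable $Z_-$ has the form allowed in the definition of $\ka(I_1)$, and $Z_+$ has the form allowed in the definition of $\ka(I_2)$. Thus $|\bbE[Z_-Z_+]|\leq\ka(I_1)\ka(I_2)+C\al(k)$, and the lemma follows.
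\end{proof}

Inequalities of this type can be iterated without accumulating the errors.

\begin{lemma}\label{Iter}
Let $\Lambda\geq1$ and $\ve\geq0$. Suppose that $\ka(I)\leq\Lambda(\ka(I_1)\ka(I_2)+\ve)$ for every interval $I$ and all $L$-separated intervals $I_1,I_2\subset I$. If $I$ contains $n$ pairwise $L$-separated intervals $J$ with $\ka(J)\leq1/(4\Lambda)$, then
$$
\ka(I)\leq2^{-n/2}+4\Lambda^2\ve.
$$
\end{lemma}
\begin{proof}
We may assume that $n\geq1$ and $4\Lambda^2\ve\leq1$. For $2^m\leq n$, let $y_m$ be the maximum of $2\Lambda\ka(I')$ over the intervals $I'$ containing $2^m$ consecutive members of the given family. Then $y_0\leq1/2$. Splitting $2^{m+1}$ members into a left and a right half, we get
$$
y_{m+1}\leq y_m^2/2+2\Lambda^2\ve\leq\max(y_m^2,4\Lambda^2\ve).
$$
Hence $y_m\leq\max(2^{-2^m},4\Lambda^2\ve)$. Now choose $m$ with $n/2<2^m\leq n$.
\end{proof}

Set $\ell=\ell(\xi)=\lfloor(400K\xi^2)^{-1}\rfloor$. We use this notation only when $\xi$ is so small that $\ell\geq1$, in which case $\ell\geq(800K\xi^2)^{-1}$. Since $V(J)\leq K|J|$,
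\begin{equation}\label{Short}
\|e^{i\xi S_J}-1\|_2\leq\tfrac1{20}\quad\text{if }|J|=\ell.
\end{equation}

\begin{proposition}\label{Decay}
For every integer $d\geq1$ there are $c_d,C_d>0$ such that if $\xi R(I)\leq c_d$ then
$$
\ka_\xi(I)\leq C_d\left(\big(\xi\sqrt{V(I)}\big)^{-d}+\al(\ell(\xi))\right).
$$
\end{proposition}
\begin{proof}
As $\xi\leq Kc_d$, we have $\ell\geq1$ if $c_d$ is small. We may assume that $t=\xi\sqrt{V(I)}$ is large. By \eqref{Short}, Lemma \ref{Cut} applies with $k=\ell$, $\mu=1/2$ and $M=\lceil t\rceil$. Since $4dM\ell\leq dt/\xi^2$, the inequality assumed in Lemma \ref{Iter} holds with $L=dt/\xi^2$, $\ve=\al(\ell)+t^{-d}$ and a constant $\Lambda=\Lambda(d)$. Lemma \ref{Seeds} with $\theta=1/(4\Lambda)$ provides at least $ct$ suitable intervals. So $\ka(I)\leq2^{-ct/2}+4\Lambda^2(\al(\ell)+t^{-d})$.
\end{proof}

\subsection{A Berry-Esseen bound via the decay of $\ka$}
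Let $\eta=\delta/3$.

\begin{proposition}\label{Reduce}
There are constants $C_0,C$ such that for every $h\geq C_0N/\sig^2$,
$$
\Delta_N\leq\frac{Ch}\sig+C\int_{\{\sig^{\eta-1}\leq\xi\leq1/h\}}\ka_\xi([1,N])\frac{d\xi}\xi.
$$
\end{proposition}
\begin{proof}
Take $C_0\geq K$, so that $h\geq1$, and apply \eqref{Esseen}. Let $\xi\leq\min(1/h,\sig^{\eta-1})$ and $t=\sig\xi$. The intervals in the definition of $\ka^*$ satisfy $\xi R(I)\leq4/C_0$. So if $C_0$ is large, Proposition \ref{Decay} with $d=\lceil4/\delta\rceil$ gives
$$
\ka^*(\xi)\leq C(t^{-d}+\xi^{2a})\leq C(t^{-d}+\sig^{-1}).
$$
By \eqref{Lind2}, these $\xi$ contribute at most
$$
\frac{CN}{\sig^3}\int_0^{\sig^\eta}t^2\left(e^{-t^2/4}+\min(1,t^{-4})+\sig^{-\delta}\right)dt\leq\frac{CN}{\sig^3}\leq\frac{Ch}\sig.
$$
For the remaining $\xi$ we use $|\Phi_N(\xi)|\leq\ka_\xi([1,N])$. There the Gaussian term contributes $O(1/\sig)$.
\end{proof}

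\section{Application to inhomogeneous Markov chains}\label{Markov}
For Markov chains an arbitrarily long block can be skipped, whatever its characteristic function is.

\begin{lemma}\label{MarkovCut}
Let $\{X_n\}$ be a Markov chain and $k\geq1$. If $I$ contains two $(k+1)$-separated intervals $I_1,I_2$, then $\ka(I)\leq\ka(I_1)\ka(I_2)+C\al(k)$.
\end{lemma}
\begin{proof}
Let $I_1$ be to the left of $I_2$, and put $j=\max I_1+1$ and $m=\min I_2-1$. Then $m-j\geq k$. Write $Ue^{i\xi S_I}W=Z_1e^{i\xi S_{[j,m]}}Z_2$, where $Z_1$ collects the factors to the left of $j$ and $Z_2$ those to the right of $m$. Let $u_1=\bbE(Z_1|X_j)$ and $u_2=\bbE(Z_2|X_m)$. Testing against functions of $X_j$ and of $X_m$ bounded by $1$, we see that $\bbE|u_1|\leq\ka(I_1)$ and $\bbE|u_2|\leq\ka(I_2)$. Condition first on $\cF_{\leq m}$ and then on $\cF_{\geq j}$. By the Markov property and \eqref{Davydov},
$$
\left|\bbE[Z_1e^{i\xi S_{[j,m]}}Z_2]\right|=\left|\bbE[u_1e^{i\xi S_{[j,m]}}u_2]\right|\leq\bbE|u_1u_2|\leq\bbE|u_1|\,\bbE|u_2|+C\al(k).
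$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMarkov}]
Let $h=C_1N/\sig^2$ with $C_1$ large, and let $\sig^{\eta-1}\leq\xi\leq1/h$. Apply Lemma \ref{Seeds} to $[1,N]$ with $\theta=1/4$ and $d=2$. We get at least $c\sig^\eta$ intervals with $\ka\leq1/4$. They are $2\sig$-separated, because $2t/\xi^2=2\sig/\xi$. By Lemma \ref{MarkovCut}, we can use Lemma \ref{Iter} with $\Lambda=1$ and $\ve=C\sig^{-a}$. Hence $\ka_\xi([1,N])\leq C\sig^{-2}$. The integral in Proposition \ref{Reduce} is then $O(\sig^{-2}\ln\sig)$, and the theorem follows.
\end{proof}

\begin{remark}\label{RemDH}
Consider a bounded additive functional of a uniformly elliptic chain, as in \cite{DH}. Such a chain mixes exponentially fast, and $\bbE S_I^4\leq C(1+V(I)^2)$, see \cite{DS} and \cite[\S3.3]{DH}. Split $[1,N]$ into blocks as in the proof of Lemma \ref{Select}, with $u=5K$. By \eqref{Add} there are $O(\sig^2)$ blocks. Their sums are bounded in $L^4$, and the corresponding pieces of the trajectory form an exponentially mixing Markov chain. Theorem \ref{ThMarkov} with $p=4$, applied to this chain, gives $\Delta_N=O(1/\sig)$. This is the Berry-Esseen theorem of \cite{DH}.
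\end{remark}

\section{Polynomial mixing, proof of Theorems \ref{ThPol} and \ref{ThPolOpt}}\label{Poly}
\subsection{The upper bound}
\begin{proof}[Proof of Theorem \ref{ThPol}]
Let $d=\lceil1/\eta\rceil$ and $h=C_1N/\sig^2+\sig^{1/(2a+1)}$, with $C_1$ large. By Proposition \ref{Decay}, $\ka_\xi([1,N])\leq C((\sig\xi)^{-d}+\xi^{2a})$ for $\xi\leq1/h$. Proposition \ref{Reduce} now gives $\Delta_N\leq C(h/\sig+\sig^{-1}+h^{-2a})$, which is the required bound.
\end{proof}

\subsection{Perturbations of product measures}\label{Pert}
Here we prepare the tools used in all the examples. We work on $\{-1,1\}^N$, with $Y_n$ the coordinates, and write $\Delta_N(\bbP)$ for the distance \eqref{Delta} under a measure $\bbP$. The constants in this subsection are absolute.

Fix a smooth even probability density supported in $[-1,1]$, and let $\psi$ be its characteristic function. Then $\psi$ is a real Schwartz function, $|\psi|\leq1$, and $\psi\geq1/2$ on $[-1,1]$. Given $h\geq2$ and $2h\leq w\leq\sqrt N$, set
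$$
G(x)=\frac14\cos(x/h)\psi(x/w)=\frac14\int e^{i\xi x}\,d\nu(\xi).
$$
Here $\nu$ is a symmetric probability measure supported within distance $1/w$ of $\pm1/h$. We would like to multiply a given measure by $1\pm G(S_N)$, which creates an oscillation of wavelength $h$ in a window of width $w$. To preserve the marginals we use instead a product of centered factors, as in the classical examples of pairwise independent variables.

\begin{lemma}\label{Wave}
Let $\bbP_0$ be the law of a sign sequence of length $N$. Suppose that $[1,N]$ is split into intervals $I_1,\dots,I_n$, $n\geq3$, whose vectors of coordinates are independent under $\bbP_0$. Suppose also that for some $\ve\leq N^{-2}$ and all $j$,
$$
|\bbE_0e^{i\xi S_{I_j}}|\leq\ve\quad\text{whenever }|\xi-1/h|\leq1/w.
$$
Define
$$
H=\frac14\int\prod_{j=1}^n\left(e^{i\xi S_{I_j}}-\bbE_0e^{i\xi S_{I_j}}\right)d\nu(\xi),\qquad\bbP_\pm=(1\pm H)\bbP_0.
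$$
If $N$ is large enough then:

(i) $H$ is real, $|H-G(S_N)|\leq N\ve$ and $|H|\leq1/2$;

(ii) $\bbP_\pm$ are laws of sign sequences, and for each $j$ they agree with $\bbP_0$ on the coordinates outside $I_j$;

(iii) $\max(\Delta_N(\bbP_+),\Delta_N(\bbP_-))\geq ch/\sqrt N$.
\end{lemma}
\begin{proof}
$H$ is real by the symmetry of $\nu$. Expanding the product gives $|H-G(S_N)|\leq((1+\ve)^n-1)/4\leq N\ve$, and (i) follows. The integral of $H$ over the coordinates in any one $I_j$ is zero. Since any two coordinates lie outside some $I_j$, this proves (ii).

Let $\Delta$ be the maximum in (iii), and let $\mathcal N$ be a centered normal variable with variance $N$. For a Schwartz function $g$, integration by parts gives
\begin{equation}\label{BV}
|\bbE_\pm g(S_N)-\bbE g(\mathcal N)|\leq\Delta\|g'\|_{L^1(\bbR)}.
\end{equation}
The same bound holds for $\bbE_0=(\bbE_++\bbE_-)/2$. By (i),
$$
\bbE_0G(S_N)^2-\frac1N\leq\bbE_0[HG(S_N)]=\frac{\bbE_+G(S_N)-\bbE_-G(S_N)}2\leq\Delta\|G'\|_{L^1}.
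$$
Using \eqref{BV} again with $g=G^2$, we obtain
$$
\bbE G(\mathcal N)^2\leq\Delta\left(\|G'\|_{L^1}+\|(G^2)'\|_{L^1}\right)+\frac1N\leq\frac{Cw}h\Delta+\frac1N.
$$
On the other hand, $\bbE G(\mathcal N)^2\geq cN^{-1/2}\int_{-w}^w\cos^2(x/h)\,dx\geq cwN^{-1/2}/2$. This proves (iii).
\end{proof}

The mixing coefficients will be estimated by the next lemma.

\begin{lemma}\label{MixPert}
Let $\bbQ=\bbQ_1\otimes\bbQ_2$ and $\bbP=(1+F)\bbQ$ be probability measures on a product of two finite sets, with $|F|\leq3/4$. Let $\bbP_1,\bbP_2$ be the marginals of $\bbP$. Then $\|\bbP-\bbP_1\otimes\bbP_2\|_{TV}\leq4\|F\|_{L^1(\bbQ)}$, and the maximal correlation between the two factors under $\bbP$ is at most $16\|F\|_{L^2(\bbQ)}$.
\end{lemma}
\begin{proof}
We have $\bbP_j=(1+F_j)\bbQ_j$, where $F_j$ is the conditional expectation of $F$ under $\bbQ$ given the $j$-th factor. So $\bbP-\bbP_1\otimes\bbP_2=\tilde F\bbQ$ with $\tilde F=F-F_1-F_2-F_1F_2$, and $\|\tilde F\|_{L^q(\bbQ)}\leq4\|F\|_{L^q(\bbQ)}$ for $q=1,2$. This gives the first claim. If $u_j$ is a function of the $j$-th factor, then
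$$
|\Cov_\bbP(u_1,u_2)|\leq\|u_1\|_{L^2(\bbQ_1)}\|u_2\|_{L^2(\bbQ_2)}\|\tilde F\|_{L^2(\bbQ)}.
$$
The second claim follows since $\bbQ_j\leq4\bbP_j$.
\end{proof}

Finally, we explain how to pass from finite sequences to an infinite one.

\begin{lemma}\label{Concat}
Suppose we are given sign sequences of lengths $N_j$ with $\Delta_{N_j}\geq h_j/\sqrt{N_j}$, where $h_j\to\infty$. Then there is an infinite sign sequence such that, for infinitely many $j$, $\Delta_N\geq h_j/(2\sqrt{N_j})$ for some $N\in[N_j,2N_j]$. Its coefficients $\beta(k)$ and $\rho(k)$ do not exceed the suprema of the corresponding coefficients of the given sequences.
\end{lemma}
\begin{proof}
Passing to a subsequence, we may assume that $n_j:=N_1+\dots+N_{j-1}=o(h_j)$. Place the sequences one after another, independently. A cut splits at most one of them, and adjoining independent variables to either side changes neither $\beta$ nor $\rho$. This gives the mixing bounds. For $N=n_j+N_j$, the sum $S_N$ differs from the sum of the $j$-th sequence by at most $n_j$, and their variances differ by $n_j$. Hence $\Delta_N\geq(h_j-Cn_j)/\sqrt{N_j}$. Also $N\leq2N_j$ for large $j$, because $h_j\leq\sqrt{N_j}$.
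\end{proof}

\subsection{Optimality}
\begin{proof}[Proof of Theorem \ref{ThPolOpt}]
Let $N$ be large, let $\bbP_0$ be the uniform measure, and put
$$
h=\lfloor c_1N^{1/(4a+2)}\rfloor,\qquad w=2h,\qquad L=\lceil8(a+3)h^2\ln N\rceil,
$$
where $c_1$ is a small constant. Split $[1,N]$ into intervals $I_j$ with lengths in $[L,2L)$. If $|\xi-1/h|\leq1/w$ then $0<\cos\xi\leq e^{-\xi^2/2}\leq e^{-1/(8h^2)}$. So Lemma \ref{Wave} applies with $\ve=N^{-a-3}$, and one of the measures $\bbP_\pm$ has $\Delta_N\geq ch/\sqrt N$. This is of order $N^{-a/(2a+1)}$.

To estimate $\beta(k)$, consider a gap $(j,j+k)$. If $k\geq4L$ then the gap contains one of the intervals of the partition. By Lemma \ref{Wave}(ii), the two sides of the gap are then independent.

Let $k<4L$, so that $k\leq N/2$. Denote by $S'$ the sum of the coordinates outside the gap. The law of these coordinates has density $1\pm F$ with respect to the uniform measure, where $F$ is the average of $H$ over the gap. By Lemma \ref{Wave}(i), $|F-G_k(S')|\leq N^{-a-2}$, where
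$$
G_k(x)=\frac14\int e^{i\xi x}\cos^{k-1}\xi\,d\nu(\xi)=\int e^{iux/h}\cos^{k-1}(u/h)\,v(u)\,du.
$$
Here $v$ is a fixed smooth function supported in $\{1/2\leq|u|\leq3/2\}$. On this set $\cos^{k-1}(u/h)\leq2e^{-k/(8h^2)}$, and the first two $u$-derivatives of $\ln\cos(u/h)$ are $O(h^{-2})$. Estimating the integral directly for $|x|\leq h$, and integrating by parts twice otherwise, we get
$$
|G_k(x)|\leq C\frac{(1+k/h^2)^2e^{-k/(8h^2)}}{(1+|x|/h)^2}\leq C_a\frac{(h^2/k)^a}{(1+|x|/h)^2}.
$$
Since $\bbP_0(S'=x)\leq C/\sqrt N$ for every integer $x$, Lemma \ref{MixPert} yields
$$
\beta(k)\leq C_a\frac{h^{2a+1}}{\sqrt N}k^{-a}+4N^{-a-2}\leq\left(C_ac_1^{2a+1}+4N^{-2}\right)k^{-a}.
$$
This is at most $Ak^{-a}$ when $c_1$ is small and $N$ is large. The infinite sequence is provided by Lemma \ref{Concat}, after decreasing $c$.
\end{proof}

\section{Exponential mixing, proof of Theorems \ref{ThExp}, \ref{ThExpOpt} and \ref{ThAny}}\label{Expo}
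\subsection{A lower bound for characteristic functions}
For $\gamma=1$, Proposition \ref{Decay} alone would give the factor $(\ln\sig)^{1/2}$. To improve on it we need to delete blocks much longer than $\ell(\xi)$. The proof of the next lemma is an approximate version of Heinrich's factorization method for $m$-dependent variables \cite{Hein}.

\begin{lemma}\label{NonVan}
There is an absolute constant $C_*$ such that if $\ell=\ell(\xi)\geq1$ and $\al(\ell)\leq e^{-C_*m}$ for an integer $m\geq1$, then $|\bbE e^{i\xi S_J}|\geq2^{-m}$ for every interval $J$ of length $m\ell$.
\end{lemma}
\begin{proof}
Split $J$ into consecutive blocks $B_1,\dots,B_m$ of length $\ell$. Let $D_j=e^{i\xi S_{B_j}}-1$ and $g_n=\bbE\prod_{j\leq n}(1+D_j)$, with $g_0=g_{-1}=1$. If $\mathcal A$ is a set of $q\geq1$ indices of the same parity, then by \eqref{Short} and \eqref{Davydov},
$$
\bbE\prod_{j\in\mathcal A}|D_j|^2\leq20^{-2q}+Cq4^q\al(\ell)\leq2\cdot20^{-2q},
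$$
provided that $C_*$ is large. Separating the even and the odd indices by the Cauchy-Schwarz inequality, we get $\bbE|D_{n-r+1}\cdots D_n|\leq2\cdot20^{-r}$.

Expand $\prod_{j\leq n}(1+D_j)$, and group the terms according to the last index $n-r$ at which the summand $1$ is chosen ($r=n$ if there is no such index). In each group the block $B_{n-r}$ is absent, so \eqref{Davydov} gives
$$
g_n=g_{n-1}+\sum_{r=1}^ng_{n-r-1}\,\bbE[D_{n-r+1}\cdots D_n]+O(2^n\al(\ell)).
$$
Assume by induction that $|g_j|\geq|g_{j-1}|/2$ for $0\leq j<n$. Then $|g_{n-r-1}|\leq2^r|g_{n-1}|$ and $1\leq2^n|g_{n-1}|$. Therefore, if $C_*$ is large,
$$
|g_n-g_{n-1}|\leq\Big(2\sum_{r\geq1}10^{-r}+C4^n\al(\ell)\Big)|g_{n-1}|\leq\frac12|g_{n-1}|.
$$
This completes the induction and shows that $|g_m|\geq2^{-m}$.
\end{proof}

\subsection{The upper bound}
\begin{proof}[Proof of Theorem \ref{ThExp}]
Let
$$
h=C_1\left(N/\sig^2+(\ln\sig)^{\frac1{2\gamma(1+\gamma)}}\right),
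$$
with $C_1$ large. By Proposition \ref{Reduce} it is enough to show that, for large $\sig$,
\begin{equation}\label{Goal}
\ka_\xi([1,N])\leq C\sig^{-2}\quad\text{if }\sig^{\eta-1}\leq\xi\leq1/h.
\end{equation}
Put $k_*=\lceil(3b^{-1}\ln\sig)^{1/\gamma}\rceil$, so that $\al(k)\leq A\sig^{-3}$ for $k\geq k_*$. If $\ell=\ell(\xi)\geq k_*$, then \eqref{Goal} follows from Proposition \ref{Decay} with $d=\lceil2/\eta\rceil$.

Suppose now that $\ell<k_*$. Then $\xi^{-2}\leq400Kk_*$. Let $m=\lceil k_*/\ell\rceil$ and $k=m\ell$, so that $k_*\leq k\leq2k_*$. We have
$$
\ell\geq\frac{h^2}{800K}\geq\frac{C_1^2}{800K}(\ln\sig)^{\frac1{\gamma(1+\gamma)}}.
$$
It follows that $m=O((\ln\sig)^{1/(1+\gamma)})$, and that $m/\ell^\gamma\leq2k_*/\ell^{1+\gamma}$ is as small as we wish when $C_1$ is large. We choose $C_1$ so that $\max(C_*,12)\,m\leq b\ell^\gamma/2$. Note that $\ell\to\infty$ as $\sig\to\infty$, uniformly in $\xi$. Hence for large $\sig$ we have $\al(\ell)\leq e^{-C_*m}$.

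By Lemma \ref{NonVan}, we may apply Lemma \ref{Cut} with this $k$ and with $\mu=2^{-m}$, $d=6$, $M=\lceil\sig^{1/2}\rceil$. So the inequality assumed in Lemma \ref{Iter} holds with
$$
\Lambda=C2^{12m},\qquad L=24Mk,\qquad\ve=(A+1)\sig^{-3}.
$$
Our two bounds on $m$ give $\Lambda=\sig^{o(1)}$ and $\Lambda\al(\ell)\leq Ce^{-b\ell^\gamma/2}=o(1)$.

Apply Lemma \ref{Select} to $[1,N]$ with $u=\sig^{1/2}$. As $L=\sig^{1/2+o(1)}$, we get at least $\sig$ pairwise $L$-separated intervals $J$ with $V(J)\geq\sig^{1/2}$ and $\xi R(J)\leq8/C_1$. By Proposition \ref{Decay} with $d=2$, for large $\sig$ each of them satisfies
$$
\ka(J)\leq C\left(k_*\sig^{-1/2}+\al(\ell)\right)\leq\frac1{4\Lambda}.
$$
Lemma \ref{Iter} now gives $\ka_\xi([1,N])\leq2^{-\sig/2}+\sig^{-3+o(1)}$, which proves \eqref{Goal}.
\end{proof}

\subsection{Blocks with a vanishing characteristic function}
The next construction shows that Lemma \ref{NonVan} is sharp up to the value of $C_*$. A perturbation which is exponentially small in $m$ and has dependence range of order $h^2$ can produce a zero at the frequency $1/h$.

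\begin{lemma}\label{Zero}
Let $h\geq2$ and $m\geq3$ be integers, and let $\ell=10h^2$. Split $[1,m\ell]$ into consecutive blocks $B_1,\dots,B_m$ of length $\ell$. There is a real function $T$ on $\{-1,1\}^{m\ell}$ such that $|T|\leq4e^{-4m}$, the average of $T$ over the coordinates of any one block is zero, and under the uniform measure
$$
\bbE\left[(1+T)e^{iS_{m\ell}/h}\right]=0.
$$
\end{lemma}
\begin{proof}
Let $\la=\cos^\ell(1/h)$, so that $0<\la\leq e^{-5}$ and $\bbE e^{iS_{m\ell}/h}=\la^m$. Set $\chi=\prod_{j=1}^m(e^{iS_{B_j}/h}-\la)$. The average of $\chi$ over any one block is zero, and
$$
\tau:=\bbE\left[(\chi+\bar\chi)e^{iS_{m\ell}/h}\right]=\left(\cos^\ell(2/h)-\la^2\right)^m+(1-\la^2)^m.
$$
Since $0\leq\cos(2/h)\leq\cos^2(1/h)$, the first term has modulus at most $\la^{2m}$. So $\tau\geq(1-\la^2)^m/2$. The function $T=-\la^m(\chi+\bar\chi)/\tau$ satisfies the required identity, and
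$$
|T|\leq\frac{4\la^m(1+\la)^m}{(1-\la^2)^m}=4\left(\frac\la{1-\la}\right)^m\leq4e^{-4m}.
$$
\end{proof}

\begin{proposition}\label{Example}
There are absolute constants $c,C,N_0>0$ with the following property. Let $h\geq2$ and $m\geq3$ be integers, $\ell=10h^2$, $N\geq N_0$ and $m\ell\leq N^{1/20}$. Then there is a sign sequence of length $N$ with $\Delta_N\geq ch/\sqrt N$ and
\begin{equation}\label{ExMix}
\max(\beta(k),\rho(k))\leq Ce^{-4m}\mathbf 1_{\{k<2\ell\}}+CN^{-1/8}\mathbf 1_{\{k<40m\ell\}}.
\end{equation}
\end{proposition}
\begin{proof}
Let $n=\lfloor N/(10m\ell)\rfloor$. Split the first $10nm\ell$ indices into \emph{long blocks} of length $m\ell$, each made of $m$ \emph{short blocks} of length $\ell$. Give each long block the density $1+T$ from Lemma \ref{Zero}, and let the remaining coordinates be uniform. Let $\bbP_0$ be the product of these laws. Since $m\geq3$, it is the law of a sign sequence.

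Group the long blocks by tens into intervals $I_1,\dots,I_n$, attaching the remaining indices to $I_n$. Then $|I_j|<20m\ell$. Take $w=N^{1/4}$. The characteristic function of a long block vanishes at $1/h$ and has Lipschitz constant at most $m\ell$. So its modulus is at most $N^{-1/5}$ when $|\xi-1/h|\leq1/w$, and Lemma \ref{Wave} applies with $\ve=N^{-2}$. Let $\bbP=(1\pm H)\bbP_0$, with the sign chosen so that $\Delta_N(\bbP)\geq ch/\sqrt N$.

The Berry-Esseen theorem for the independent long blocks gives $\Delta_N(\bbP_0)\leq Cm\ell/\sqrt N$. The function $\psi(x/w)^2$ has total variation $O(1)$. Hence, as in \eqref{BV}, $\bbE_0\psi(S_N/w)^2\leq C(w+m\ell)/\sqrt N\leq CN^{-1/4}$. By Lemma \ref{Wave}(i),
\begin{equation}\label{Hsmall}
\|H\|_{L^2(\bbP_0)}\leq CN^{-1/8}.
\end{equation}

Consider a gap $(j,j+k)$, and suppose first that $k\geq2\ell$. If a long block meets both sides of the gap, then one of its short blocks lies inside the gap. The coordinates of this long block outside the gap are then uniformly distributed under $\bbP_0$. Thus the two sides are independent under $\bbP_0$. The density of their joint law under $\bbP$ with respect to their joint law under $\bbP_0$ is a conditional expectation of $1\pm H$. So Lemma \ref{MixPert} and \eqref{Hsmall} give the bound $CN^{-1/8}$. If $k\geq40m\ell$, the gap contains one of $I_1,\dots,I_n$, and this density equals $1$ by Lemma \ref{Wave}(ii).

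For $k<2\ell$ it is enough to consider $k=1$. Let $\bbQ$ be obtained from $\bbP_0$ by making the long block containing $j$, if there is one, uniformly distributed. Under $\bbQ$ the vectors $(Y_l)_{l\leq j}$ and $(Y_l)_{l>j}$ are independent. Moreover $\bbP=(1\pm H)(1+T)\bbQ$, where $T$ is evaluated on that long block, or is $0$ if there is none. This density differs from $1$ by at most $3/4$ pointwise. Since $\bbQ\leq2\bbP_0$, it differs from $1$ by at most $C(e^{-4m}+N^{-1/8})$ in $L^2(\bbQ)$. Another application of Lemma \ref{MixPert} completes the proof of \eqref{ExMix}.
\end{proof}

\subsection{Optimality}
\begin{proof}[Proof of Theorem \ref{ThExpOpt}]
We use Proposition \ref{Example} with
$$
h=\left\lfloor c_1(\ln N)^{\frac1{2\gamma(1+\gamma)}}\right\rfloor,\qquad m=\lceil b(2\ell)^\gamma+C_1\rceil,
$$
which is allowed for large $N$. If $C_1\geq3$ is large in terms of $A$, the first term in \eqref{ExMix} is at most $\frac A2e^{-bk^\gamma}$. Next, $m\ell=O(h^{2+2\gamma})$, so for small $c_1$ we have $b(40m\ell)^\gamma\leq\frac1{16}\ln N$. Hence for large $N$ and $k<40m\ell$,
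$$
CN^{-1/8}\leq\tfrac A2N^{-1/16}\leq\tfrac A2e^{-bk^\gamma}.
$$
The resulting sequence has the required mixing rate, and $\Delta_N\geq ch/\sqrt N$. The infinite sequence is provided by Lemma \ref{Concat}, after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThAny}]
For each integer $h\geq2$, first choose $m$ so large that $Ce^{-4m}\leq\frac12\min_{k<2\ell}b_k$. Then choose $N$ so large that Proposition \ref{Example} applies and $CN^{-1/8}\leq\frac12\min_{k<40m\ell}b_k$. We obtain a sign sequence with $\max(\beta(k),\rho(k))\leq b_k$ for all $k$ and $\sqrt N\Delta_N\geq ch$. As $h$ is arbitrary, the theorem follows from Lemma \ref{Concat}.
\end{proof}

\end{document}
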